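# Ivory's Identity and Real-Analytic Isospectral Two-Tori. The Liouville Case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Laplace spectrum does not determine a real-analytic metric on the two-torus. The examples are Liouville metrics $(U(x)+V(y))(dx^2+dy^2)$. They can be taken arbitrarily close to the flat square torus, with trigonometric polynomials $U,V$ of degree two. The phenomenon is generic in this class: if the lattice is not symmetric in the coordinate axes, an open dense set of Liouville metrics has an isospectral, non-isometric partner. The proof rests on a heat kernel version of Ivory's theorem on the diagonals of a coordinate rectangle. We also prove a converse. For generic periods, and among polynomial Liouville metrics of bounded degree, the isospectral set of a generic nearly flat metric consists of exactly two isometry classes.

*Key words:* isospectral surfaces; Liouville metrics; heat kernel; Ivory's theorem; Hill's equation

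*2020 Mathematics Subject Classification:* 58J53; 35K08; 34A55; 37J35

## 1 Introduction and summary

This paper deals with the inverse spectral problem for real-analytic surfaces of genus one. Isospectral, non-isometric closed surfaces were first found by Vignéras [14]. Sunada's covering construction [12] later gave examples of small genus, down to genus three [4] and genus two [2], and it produces real-analytic metrics as easily as smooth ones. We know of no published example in genus one.

There are reasons to expect rigidity in that case, at least for analytic metrics with integrable geodesic flow. Flat two-tori are determined by their spectra. Zelditch [15] proved that a generic analytic surface of revolution of simple type is determined by its spectrum within that class. The standard integrable metrics on the torus are the Liouville metrics. For generic ones, Henheik, Kaloshin, Li and Vig [9] ruled out nontrivial isospectral deformations that stay in the conformal class and are linear in the parameter.

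Three questions arise. Is a real-analytic metric on the two-torus determined by its spectrum? Is a typical Liouville metric so determined? If not, how large is the ambiguity? We answer the first two in the negative, and the third for polynomial metrics near a flat one.

The simplest example lives on $\mathbb R^2/\mathbb Z^2$. With $X=2\pi(2x+y)$, $Y=2\pi(2y-x)$ and $0<\varepsilon<1/6$, the two metrics

$$g_\pm=\big(1+\varepsilon(\cos X\pm\sin 2X+2\cos Y+2\sin 2Y)\big)(dx^2+dy^2) \tag{1.1}$$

are isospectral and not isometric.

To describe the general setting, fix $a,b>0$ and smooth real functions $U,V$ with periods $a,b$. We assume throughout that

$$F(x,y)\equiv U(x)+V(y)>0, \tag{1.2}$$

and we equip the plane with the metric and Laplacian

$$g\equiv F\,(dx^2+dy^2),\qquad \Delta\equiv-F^{-1}(\partial_x^2+\partial_y^2). \tag{1.3}$$

We also put

$$P\equiv a\mathbb Z\times b\mathbb Z,\qquad r(x,y)\equiv(-x,y). \tag{1.4}$$

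Each subgroup $\Lambda\subset P$ of finite index gives two Riemannian tori,

$$M\equiv(\mathbb R^2/\Lambda,\,g),\qquad M'\equiv(\mathbb R^2/r\Lambda,\,g). \tag{1.5}$$

We call $\Lambda$ *twisted* if $r\Lambda\ne\Lambda$. The map $r$ identifies $M'$ with $\mathbb R^2/\Lambda$ carrying the conformal factor $U(-x)+V(y)$.

In general $r$ is not an isometry of $g$. Nevertheless, the heat kernel $K$ of $(\mathbb R^2,g)$ satisfies

$$K\big(t;(x,y),(x',y')\big)=K\big(t;(x',y),(x,y')\big). \tag{1.6}$$

This identity lets $r$ act on the terms of the heat trace as if it were an isometry.

As $t\to0$, (1.6) says that the two diagonals of a coordinate rectangle have equal length. This is Ivory's theorem, in the form given to it for Liouville nets by Blaschke and Zwirner; see [10]. We have not seen (1.6) stated, but its proof is short and it may be known.

Two other precedents should be named. For Schrödinger operators on flat tori, reflecting one summand of a separable potential is a familiar source of isospectrality, cf. Eskin, Ralston and Trubowitz [6]. Gordon and Schueth [7] construct both isospectral potentials and conformally equivalent isospectral metrics, in higher dimensions.

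The paper is arranged as follows.

- Section 2 proves (1.6) and shows that it characterizes conformal factors of the form (1.2).
- Section 3 shows that $M$ and $M'$ are isospectral. They even have the same pointwise spectral functions and the same marked minimal lengths (Theorem 3.1).
- Section 4 shows that for twisted $\Lambda$ they are generically non-isometric (Theorem 4.2). This yields (1.1), as well as analytic pairs in a dense set of conformal classes.
- Section 5 contains the converse (Theorem 5.4). Its one-dimensional step adapts an argument of Colin de Verdière [5] and Guillemin and Wang [8].

Appendix A states the facts we use about Hill's equation, and Appendix B proves Lemma 5.1.

Our pairs are locally isometric, and the converse concerns only polynomial Liouville metrics on a fixed torus. We obtain nothing for the two-sphere.

## 2 The kernel identity

Let $F$ be any smooth, positive, $P$-periodic function, and define $g$ and $\Delta$ by (1.3). The metric $g$ is complete. Its heat kernel $K(t;z,z')$, taken with respect to the area form $F\,dx\,dy$, is smooth, positive, symmetric and invariant under isometries.

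For $s>0$ consider the operator

$$L_s\equiv-\partial_x^2-\partial_y^2+sF$$

on $L^2(\mathbb R^2,dx\,dy)$. It is bounded below by $s\min F>0$, and $(\Delta+s)^{-1}f=L_s^{-1}(Ff)$. The kernel of $L_s^{-1}$ with respect to Lebesgue measure is therefore

$$G_s(z,z')=\int_0^\infty e^{-st}K(t;z,z')\,dt. \tag{2.1}$$

The advantage of $L_s$ over $\Delta$ is that it splits when $F$ does.

**Theorem 2.1.** *The heat kernel satisfies (1.6) for all $t>0$ and all pairs of points if and only if $F$ has the form $U(x)+V(y)$.*

*Proof.* Suppose $F=U+V$. Then

$$L_s=A\otimes1+1\otimes B,\qquad A=-\partial_x^2+sU,\qquad B=-\partial_y^2+sV.$$

The semigroups $e^{-\tau A}$ and $e^{-\tau B}$ have positive kernels $k_A(\tau;x,x')$ and $k_B(\tau;y,y')$. Each is symmetric in its two spatial arguments, because $A$ and $B$ are real and self-adjoint. From $L_s^{-1}=\int_0^\infty e^{-\tau L_s}d\tau$ we get, almost everywhere,

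$$G_s\big((x,y),(x',y')\big)=\int_0^\infty k_A(\tau;x,x')\,k_B(\tau;y,y')\,d\tau .$$

The right-hand side is unchanged by $x\leftrightarrow x'$.

Hence, for almost every pair of points, the two sides of (1.6) have finite and equal Laplace transforms at $s=1,2,\dots$. By the Weierstrass theorem in the variable $e^{-t}$, they agree for all $t>0$. Continuity extends this to every pair of points.

Conversely, assume (1.6). Then $G_1$ is invariant under $x\leftrightarrow x'$. Off the diagonal it is smooth and positive, and it satisfies

$$(\partial_x^2+\partial_y^2+\partial_{x'}^2+\partial_{y'}^2)\,G_1=\big(F(x,y)+F(x',y')\big)\,G_1 .$$

The operator on the left commutes with the interchange. Therefore

$$F(x,y)+F(x',y')=F(x',y)+F(x,y'),$$

and fixing $(x',y')$ gives the asserted form of $F$. ∎

From now on (1.2) is in force, and $d$ denotes the distance function of $(\mathbb R^2,g)$.

**Corollary 2.2.** *For all $z\in\mathbb R^2$, $\gamma\in P$ and $t>0$,*

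$$K(t;z,z+\gamma)=K(t;z,z+r\gamma),\qquad d(z,z+\gamma)=d(z,z+r\gamma). \tag{2.2}$$

*Proof.* Write $z=(x,y)$ and $\gamma=(p,q)$. Translation by $(-p,0)\in P$ is an isometry. Applying (1.6) and then this translation, we obtain

$$K\big(t;(x,y),(x+p,y+q)\big)=K\big(t;(x+p,y),(x,y+q)\big)=K\big(t;(x,y),(x-p,y+q)\big).$$

The second identity follows from Varadhan's formula $d^2=-\lim_{t\to0}4t\log K$ [13]. ∎

## 3 Isospectrality of the tori $M$ and $M'$

The heat kernel of $M$ is obtained by summing $K$ over deck transformations:

$$K_M(t;z,z')=\sum_{\gamma\in\Lambda}K(t;z,z'+\gamma). \tag{3.1}$$

The same holds for $M'$, with $r\Lambda$ in place of $\Lambda$.

For $\lambda\ge0$, let $e_M(\lambda;z)$ be the sum of $|\phi(z)|^2$ over an orthonormal basis of the $\lambda$-eigenspace of $M$, viewed as a function on $\mathbb R^2$. For $\gamma\ne0$, let $\ell_M(\gamma)$ be the length of a shortest closed geodesic in the free homotopy class $\gamma$.

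**Theorem 3.1.** *For every finite-index subgroup $\Lambda\subset P$, the tori $M$ and $M'$ have the same Laplace spectrum, counted with multiplicity. Moreover,*

$$e_M(\lambda;z)=e_{M'}(\lambda;z),\qquad \ell_M(\gamma)=\ell_{M'}(r\gamma), \tag{3.2}$$

*for all $\lambda\ge0$, $z\in\mathbb R^2$ and $\gamma\in\Lambda\setminus\{0\}$.*

*Proof.* By (3.1) and (2.2),

$$K_M(t;z,z)=K_{M'}(t;z,z). \tag{3.3}$$

Both sides are $P$-periodic in $z$, and $\Lambda$ and $r\Lambda$ have the same index in $P$. Integration over fundamental domains shows that the heat traces agree. Hence so do the spectra.

Next, $K_M(t;z,z)=\sum_\lambda e^{-t\lambda}e_M(\lambda;z)$. The first identity in (3.2) thus follows from (3.3) and the uniqueness of Dirichlet series. The second follows from (2.2), since $\ell_M(\gamma)=\min_z d(z,z+\gamma)$. ∎

## 4 Non-isometric pairs

Let $u_n$ and $v_n$ be the Fourier coefficients of $U$ and $V$, so that $U(x)=\sum_n u_ne^{2\pi inx/a}$, and likewise for $V$. We impose

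$$\operatorname{Im}(u_1^2\,\overline{u_2})\ne0,\qquad \operatorname{Im}(v_1^2\,\overline{v_2})\ne0,\qquad |u_1|\ne|v_1|. \tag{4.1}$$

These conditions are open in the uniform topology. They can be achieved by an arbitrarily small change of $u_1,u_2,v_1,v_2$ and their conjugates. So they define an open dense set among smooth pairs $(U,V)$, among real-analytic pairs, and among trigonometric polynomials of degree at most $N$, for each $N\ge2$.

**Lemma 4.1.** *Under (4.1), every isometry of $(\mathbb R^2,g)$ is a translation by a vector in $P$.*

*Proof.* An isometry $\Phi$ is a conformal diffeomorphism of the plane. Hence $\Phi(z)=\rho Rz+c$, with $\rho>0$ and $R\in O(2)$, and $\rho^2F\circ\Phi=F$. Comparing maxima gives $\rho=1$.

It follows that $R^T$ permutes the frequencies of $F$ and preserves the moduli of the corresponding Fourier coefficients. These frequencies lie on the two axes. Since $u_1v_1\ne0$, the shortest nonzero ones on the axes are $\pm(2\pi/a,0)$ and $\pm(0,2\pi/b)$. So $R$ either preserves each axis or exchanges them. An exchange would force $|u_1|=|v_1|$.

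Thus $R=\operatorname{diag}(\epsilon_1,\epsilon_2)$ with $\epsilon_j=\pm1$, and

$$U(\epsilon_1x+c_1)=U(x),\qquad V(\epsilon_2y+c_2)=V(y).$$

If $\epsilon_1=-1$, then $u_n=\overline{u_n}\,e^{-2\pi inc_1/a}$ for all $n$. This makes $u_1^2\overline{u_2}$ real, contrary to (4.1). Hence $\epsilon_1=1$, and in the same way $\epsilon_2=1$. Finally, $u_1v_1\neq0$ forces $c\in P$. ∎

**Theorem 4.2.** *Let $\Lambda$ be twisted and let $U,V$ satisfy (4.1). Then the metrics*

$$\big(U(x)+V(y)\big)(dx^2+dy^2),\qquad \big(U(-x)+V(y)\big)(dx^2+dy^2) \tag{4.2}$$

*on $\mathbb R^2/\Lambda$ are isospectral and not isometric.*

*Proof.* These two tori are isometric to $M$ and $M'$, so Theorem 3.1 gives isospectrality. An isometry $M\to M'$ would lift to an isometry of $(\mathbb R^2,g)$ that conjugates $\Lambda$ to $r\Lambda$. By Lemma 4.1 the lift is a translation. This gives $\Lambda=r\Lambda$, a contradiction. ∎

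**Corollary 4.3.** *The real-analytic metrics (1.1) are isospectral and not isometric. Real-analytic pairs of this kind, arbitrarily close to a flat metric, also exist in every conformal class $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ for which $\operatorname{Re}\tau$ is rational with reduced denominator at least $3$. These classes are dense in moduli space.*

*Proof.* For (1.1), use the orthonormal coordinates $(2x+y)/\sqrt5$ and $(2y-x)/\sqrt5$. In these coordinates $a=b=1/\sqrt5$, and $\mathbb Z^2$ becomes

$$\Lambda=\{a(j,k): j,k\in\mathbb Z,\ j+2k\equiv0 \bmod 5\}.$$

This lattice contains $a(2,-1)$ but not $a(-2,-1)$, so it is twisted. For $g_+$ we have $u_1=\varepsilon/2$, $u_2=-i\varepsilon/2$, $v_1=2u_1$ and $v_2=2u_2$. Hence (4.1) holds, and $g_\pm$ are the two metrics (4.2).

Now let $\tau=k/n+i\eta$, with $\gcd(k,n)=1$ and $n\ge3$. Take $a=1/n$ and $b=\eta$. Then $\Lambda=\mathbb Z+\tau\mathbb Z$ lies in $P$. The vector $r\tau=\tau-2k/n$ is not in $\Lambda$, so Theorem 4.2 applies. ∎

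These pairs do not arise from Sunada's construction. Suppose $M$ and $M'$ were quotients of a common finite Riemannian cover by almost conjugate subgroups of a finite isometry group. By Lemma 4.1 that group would be abelian. Almost conjugate subgroups of an abelian group coincide, so $M$ and $M'$ would be isometric.

## 5 The isospectral set of a nearly flat metric

In this section we fix a twisted lattice $\Lambda$ and an integer $N\ge2$, and we assume

$$(a/b)^2\notin\mathbb Q. \tag{5.1}$$

Let $\mathcal L_N$ be the set of positive functions $c+U(x)+V(y)$. Here $c$ is a constant, and $U,V$ are real trigonometric polynomials of mean zero and degree at most $N$, with periods $a,b$. We identify such a function with the metric it defines on $\mathbb R^2/\Lambda$.

The first step passes from the spectrum of the torus to one-dimensional spectral data. Its proof is given in Appendix B.

**Lemma 5.1.** *There is a neighborhood $\mathcal N$ of $1$ in $\mathcal L_N$ with the following property. Suppose $1+U+V$ and $1+\tilde U+\tilde V$ lie in $\mathcal N$ and are isospectral. Then, for every $\hbar>0$, the operators $-\hbar^2\partial_x^2+U$ and $-\hbar^2\partial_x^2+\tilde U$ on $\mathbb R/a\mathbb Z$ are isospectral. The same holds for $V$ and $\tilde V$ on $\mathbb R/b\mathbb Z$.*

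The second step solves the resulting one-dimensional problem.

**Lemma 5.2.** *Let $U,\tilde U$ be real-analytic on $\mathbb R/a\mathbb Z$, and let $U$ attain its minimum at exactly one point. If $-\hbar^2\partial_x^2+U$ and $-\hbar^2\partial_x^2+\tilde U$ are isospectral for all $\hbar>0$, then $\tilde U(x)=U(c\pm x)$ for some $c$ and some choice of sign.*

*Proof.* By (A.2), the integrals $\int e^{-tU}dx$ and $\int e^{-tU}U'^2dx$ agree with those of $\tilde U$ for all $t>0$. So the images of the measures $dx$ and $U'^2dx$ under $U$ agree with the corresponding images for $\tilde U$. In particular, $\tilde U$ is nonconstant and has the same minimum value $w_0$.

For $w$ slightly larger than $w_0$, the two image measures have densities

$$\alpha(w)=\sum_{U(x)=w}|U'(x)|^{-1},\qquad \beta(w)=\sum_{U(x)=w}|U'(x)|.$$

Each sum has two terms, whose ratio tends to $1$ as $w\downarrow w_0$. Thus $\alpha\beta\to4$. If $\tilde U$ attains its minimum at $k$ points, its sums have $2k$ terms, and the Cauchy–Schwarz inequality gives $\alpha\beta\ge4k^2$. Hence $k=1$.

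The two slopes $|U'|$ at level $w$ have sum $\beta$ and product $\beta/\alpha$. They therefore coincide with those of $\tilde U$ as an unordered pair. By analyticity in $w$, a fixed branch of $U^{-1}$ has the same derivative, up to sign, as a fixed branch of $\tilde U^{-1}$. So $\tilde U(x)=U(c\pm x)$ on an interval, and then everywhere. ∎

It remains to see that an isospectral partner of a nearly flat metric is itself nearly flat.

**Lemma 5.3.** *Let $F_j,\tilde F_j\in\mathcal L_N$ be isospectral for each $j$, and suppose $F_j\to1$. Then $\tilde F_j\to1$.*

*Proof.* The heat trace of a closed surface determines its area and the integral of its squared Gauss curvature [11]. So the mean of $\tilde F_j$ tends to $1$, and

$$\int \frac{\big((\partial_x^2+\partial_y^2)\log\tilde F_j\big)^2}{4\tilde F_j}\,dx\,dy\to0 .$$

The Fourier coefficients of a positive function are bounded by its mean, so the sequence $\tilde F_j$ is bounded. Let $H\ge0$ be a limit point. It is a trigonometric polynomial of mean $1$.

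By Fatou's lemma, $\log H$ is harmonic where $H>0$. Analyticity then gives

$$H\,(\partial_x^2+\partial_y^2)H=H_x^2+H_y^2$$

everywhere. Integrating by parts over the torus, we find $\int(H_x^2+H_y^2)=0$. Hence $H=1$. ∎

**Theorem 5.4.** *Let $\Lambda$ be twisted, let $N\ge2$, and assume (5.1). There is $\delta>0$ for which the following holds. Let $F=1+U+V\in\mathcal L_N$ satisfy $\max|U|+\max|V|<\delta$, and let each of $U,V$ attain its minimum at exactly one point per period. Then the elements of $\mathcal L_N$ isospectral to $F$ are precisely the functions*

$$1+U(c_1\pm x)+V(c_2\pm y),\qquad c_1,c_2\in\mathbb R, \tag{5.2}$$

*with independent signs. If (4.1) holds as well, they form exactly two isometry classes.*

*Proof.* Let $\tilde F\in\mathcal L_N$ be isospectral to $F$. The areas agree, so $\tilde F$ has constant term $1$. By Lemma 5.3 we can choose $\delta$ so small that $F$ and every such $\tilde F$ lie in $\mathcal N$. Lemmas 5.1 and 5.2 then show that $\tilde F$ has the form (5.2).

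Conversely, translations and $z\mapsto-z$ are isometries of the flat torus $\mathbb R^2/\Lambda$. So each function (5.2) defines a metric isometric to $M$ or to $M'$. These two tori are isospectral by Theorem 3.1. Under (4.1) they are not isometric, by Theorem 4.2. ∎

Having a unique, nondegenerate minimum is an open dense condition on $U$ and on $V$. Thus the count of two holds on an open dense subset of the $\delta$-ball.

## A Hill's equation

We use three standard facts. Let $U$ be a real trigonometric polynomial with period $a$ and mean zero.

**Band functions.** Let $\xi\in\mathbb R\setminus(\pi/a)\mathbb Z$. Then $\xi^2$ is a simple eigenvalue of $(-i\partial_x+\xi)^2$ on $\mathbb R/a\mathbb Z$. By analytic perturbation theory, for small $\lambda U$ the equation $-u''-\lambda Uu=\mu u$ has a solution $u$ close to $e^{i\xi x}$, with $e^{-i\xi x}u$ periodic and

$$\mu=\mu(\xi;\lambda U)=\xi^2+\sum_{j\ge2}\lambda^j\,m_j(U;\xi). \tag{A.1}$$

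The function $\mu$ is jointly analytic in $\xi$ and the coefficients of $\lambda U$.

The Rayleigh–Schrödinger recursion shows that $m_j$ is a homogeneous polynomial of degree $j$ in the coefficients of $U$. Each of its finitely many terms contains $j-1$ factors of the form $1/(k(2\xi+k))$, with $0\ne k\in(2\pi/a)\mathbb Z$. So $m_j$ is rational in $\xi$ and vanishes at $\xi=\infty$.

**The discriminant.** Let $D_U(\lambda,\mu)$ be the trace of the monodromy matrix of $-u''-\lambda Uu=\mu u$. It is entire in $(\lambda,\mu)$, and

$$D_U\big(\lambda,\mu(\xi;\lambda U)\big)=2\cos a\xi .$$

For real $\lambda$, the zeros of $D_U(\lambda,\cdot)-2$, counted with multiplicity, are the periodic eigenvalues of $-\partial_x^2-\lambda U$.

**The semiclassical trace.** For any smooth periodic $U$ and fixed $t>0$, the Wigner–Kirkwood expansion (cf. [8]) reads

$$\operatorname{Tr}e^{-t(-\hbar^2\partial_x^2+U)}=\frac1{\hbar\sqrt{4\pi t}}\left(\int_0^ae^{-tU}\Big(1-\frac{\hbar^2t^3}{12}U'^2\Big)dx+o(\hbar^2)\right),\qquad\hbar\to0. \tag{A.2}$$

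## B Proof of Lemma 5.1

Let $P^*=(2\pi/a)\mathbb Z\times(2\pi/b)\mathbb Z$ and $\Lambda^*\supset P^*$ be the dual lattices. Since $\Lambda$ is twisted, there is $\xi^0\in\Lambda^*$ with $r\xi^0\notin\Lambda^*$. We have

$$r\xi^0=\xi^0-(2\xi_1^0,0)=-\xi^0+(0,2\xi_2^0).$$

Therefore $\xi^0_1\notin(\pi/a)\mathbb Z$ and $\xi^0_2\notin(\pi/b)\mathbb Z$. The same is true at every point of the grid

$$\Gamma\equiv\xi^0+P^*=\Gamma_1\times\Gamma_2\subset\Lambda^* .$$

We first identify the eigenvalues attached to this grid. Fix $\xi\in\Gamma$. For small $(U,V)$, the implicit function theorem gives an analytic solution $\lambda=\lambda_\xi(U,V)$ of

$$\lambda=\mu(\xi_1;\lambda U)+\mu(\xi_2;\lambda V),\qquad \lambda_\xi(0,0)=|\xi|^2. \tag{B.1}$$

The second band function in (B.1) refers to the period $b$. Let $u(x)$ and $v(y)$ be the corresponding Bloch solutions. The four products of $u$ or $\bar u$ with $v$ or $\bar v$ all satisfy

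$$-(\partial_x^2+\partial_y^2)\phi=\lambda_\xi\,(1+U+V)\,\phi .$$

The product close to $e^{i\eta\cdot z}$, where $\eta=(\pm\xi_1,\pm\xi_2)$, is $\Lambda$-periodic whenever $\eta\in\Lambda^*$.

By (5.1), these $\eta$ are the only vectors in $\Lambda^*$ of length $|\xi|$. So the products account for the full multiplicity of the flat eigenvalue $|\xi|^2$. Eigenvalues depend continuously on the metric, and it follows that $\lambda_\xi(U,V)$ is the only eigenvalue near $|\xi|^2$.

Two isospectral metrics sufficiently close to the flat one therefore have the same $\lambda_\xi$. How close they must be depends on $\xi$. Put

$$d_j(\xi_1)\equiv m_j(U;\xi_1)-m_j(\tilde U;\xi_1),\qquad d_j'(\xi_2)\equiv m_j(V;\xi_2)-m_j(\tilde V;\xi_2).$$

Subtracting the two equations (B.1), we see that isospectrality forces the vanishing of

$$E_\xi\equiv\sum_{j\ge2}\lambda_\xi(U,V)^j\,\big(d_j(\xi_1)+d_j'(\xi_2)\big). \tag{B.2}$$

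We next show that finitely many of these equations imply the vanishing of all $d_j$ and $d_j'$. Let $\mathcal O$ be the Noetherian local ring of real convergent power series in the coefficients of $(U,V,\tilde U,\tilde V)$, and let $\mathfrak m$ be its maximal ideal. Let $I\subset\mathcal O$ be the ideal generated by all $d_j(\xi_1)$ and $d_j'(\xi_2)$, with $j\ge2$ and $\xi\in\Gamma$.

The $j$th term of (B.2) lies in $I\cap\mathfrak m^j$. Krull's intersection theorem thus gives $E_\xi\in I$. By the Artin–Rees lemma there is $J$ with $I\cap\mathfrak m^{J+1}\subset\mathfrak mI$; see [1] for both results. Hence

$$E_\xi\equiv\sum_{j=2}^J|\xi|^{2j}\big(d_j(\xi_1)+d_j'(\xi_2)\big)\pmod{\mathfrak mI}. \tag{B.3}$$

Moreover, the generators with $j\le J$ span the finite-dimensional space $I/\mathfrak mI$.

We claim that the $E_\xi$ span it too. Let $\varphi$ be a linear functional on $I/\mathfrak mI$ that annihilates every $E_\xi$, and set

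$$f_j(\xi_1)=\varphi(d_j(\xi_1)),\qquad h_j(\xi_2)=\varphi(d_j'(\xi_2)).$$

By Appendix A, these functions on $\Gamma_1$ and $\Gamma_2$ are restrictions of rational functions vanishing at infinity. From (B.3) we obtain

$$\sum_{j=2}^J(\xi_1^2+\xi_2^2)^j\big(f_j(\xi_1)+h_j(\xi_2)\big)=0. \tag{B.4}$$

This holds on a product of two infinite sets, and hence identically.

Suppose some $f_j$ is nonzero. Then it has a pole, at $\xi_1=p$ say. Let $k$ be the highest pole order at $p$ among $f_2,\dots,f_J$, and let $c_j$ be the coefficient of $(\xi_1-p)^{-k}$ in $f_j$. Then (B.4) gives

$$\sum_jc_j(p^2+\xi_2^2)^j=0$$

for all $\xi_2$. So every $c_j$ vanishes, contradicting the choice of $k$. Thus all $f_j$ vanish, and by symmetry so do all $h_j$. Hence $\varphi=0$, which proves the claim.

By Nakayama's lemma, finitely many $E_\xi$ generate $I$. By Hilbert's basis theorem, finitely many of the polynomials $d_j(\xi_1)$, $d_j'(\xi_2)$ generate all the others in the polynomial ring. Each of these finitely many polynomials is an $\mathcal O$-linear combination of the chosen $E_\xi$. So there is a single neighborhood $\mathcal N$ on which isospectrality implies

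$$m_j(U;\xi_1)=m_j(\tilde U;\xi_1),\qquad m_j(V;\xi_2)=m_j(\tilde V;\xi_2),\qquad j\ge2,\quad\xi\in\Gamma .$$

Both sides of each equation are rational in $\xi_1$ or $\xi_2$, so they agree identically.

It follows that $\mu(\xi_1;\lambda U)=\mu(\xi_1;\lambda\tilde U)$ for $(\lambda,\xi_1)$ near $(0,\xi_1^0)$. Since $\xi_1^0\ne0$, the map $(\lambda,\xi_1)\mapsto(\lambda,\mu)$ is a local diffeomorphism there. Thus $D_U$ and $D_{\tilde U}$ agree on an open subset of $\mathbb R^2$, and therefore everywhere. Taking $\lambda=-\hbar^{-2}$ gives the assertion for $U$ and $\tilde U$. The argument for $V$ and $\tilde V$ is the same. ∎
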